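\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{topsep=3pt,itemsep=2pt,parsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\eps}{\varepsilon}
\title{A 2.961-Approximation for\\Capacitated Facility Location with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We present a deterministic polynomial-time $2.961$-approximation for metric capacitated facility location with outliers. Opening costs and hard capacities are arbitrary, and neither a capacity nor the outlier budget is exceeded. The previous published factor was $60/11+\eps$, and even without outliers it was $5+\eps$. Our algorithm raises a common rejection penalty and opens a facility when its dual price in a flow problem reaches a precomputed radius. Openings are paid for by a potential that adds the prices of some residual demand to the value of the flow. These payments remain valid at every larger penalty, so no facility is ever closed and meeting the quota costs one extra facility. With the residual demand chosen by a convex quadratic program, we obtain a solution costing essentially $2$ times the opening cost plus $49/8$ times the service cost of any feasible solution. Cost scaling and greedy augmentation balance the two coefficients.
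\end{abstract}

\section{Introduction}\label{sec:intro}
Facility location asks which sites to open in a metric space and how to assign clients to them. Every open site is paid for, every client pays the distance to its site, and the total is to be minimized.

In \emph{capacitated facility location} (CFL), a facility can be opened only once and can serve only a prescribed number of clients. P\'al, Tardos, and Wexler~\cite{PTW01} gave the first constant factor for nonuniform capacities. The best published factor we know of is $5+\eps$, due to Bansal, Garg, and Gupta~\cite{BGG12}. Both algorithms use local search. In \emph{facility location with outliers}, introduced by Charikar, Khuller, Mount, and Narasimhan~\cite{CKMN01}, a given number of clients may be left out at no charge.

\emph{Capacitated facility location with outliers} (CFLO) has both features. Dabas~\cite{Dabas26} recently gave its first constant-factor approximation for arbitrary opening costs, with factor $60/11+\eps$. That algorithm extends the local search for CFL and inherits its factor five. We use a different algorithm and bring the factor below three.

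\paragraph{Problem and result.}
The input consists of $m$ facilities $F$ and $n$ unit-demand clients $C$ in a metric $c$, opening costs $f_i\ge0$, integer capacities $u_i$, and a quota $q\le n$. All data are rational, and $L=n-q$ is the outlier budget. A solution $S$ opens $F_S\subseteq F$ and assigns a set $C_S\subseteq C$ by a map $\sigma_S:C_S\to F_S$ that sends at most $u_i$ clients to each facility $i$. It is \emph{feasible} if $|C_S|\ge q$. Its costs are
\[
 c_f(S)=\sum_{i\in F_S}f_i,\qquad
 c_s(S)=\sum_{j\in C_S}c_{\sigma_S(j),j},\qquad
 c(S)=c_f(S)+c_s(S).
\]
We write $\OPT$ for the least cost of a feasible solution.

\begin{theorem}\label{thm:main}
Metric capacitated facility location with outliers, with arbitrary opening costs and nonuniform hard capacities, has a deterministic polynomial-time $2.961$-approximation.
\end{theorem}

The case $q=n$ gives the same factor for CFL. We derive Theorem~\ref{thm:main} from a bound with separate coefficients for the two costs.

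\begin{theorem}\label{thm:bifactor}
For $0<\eps\le1$, one can compute, deterministically and in time polynomial in the input length and $1/\eps$, a feasible solution $S$ such that every feasible solution $O$ satisfies
\[
 c(S)\le(1+\eps)\Bigl(2c_f(O)+\frac{49}{8}c_s(O)\Bigr).
\]
\end{theorem}

These results do not determine the approximability of the problem. Guha and Khuller~\cite{GK99} proved a hardness bound of $1.463$ for the uncapacitated case, and we give no stronger bound. We also do not reach the factor $2$ that Mahdian, Ye, and Zhang~\cite{MYZ06} obtained for soft capacities without outliers.

\subsection{Capacities and outliers in earlier work}
Factors near three were known under uniformity assumptions. Aggarwal et al.~\cite{ALB13} obtained $3+\eps$ for CFL with uniform capacities. For CFLO with uniform opening costs, Dabas, Garg, and Gupta~\cite{DGG24} obtained $6.373+\eps$, and Friggstad and Wu~\cite{FW26} obtained $3+\eps$. Theorem~\ref{thm:main} improves on these factors without either assumption.

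The natural linear relaxation of CFL has an unbounded integrality gap. An, Singh, and Svensson~\cite{ASS14} found a relaxation with constant gap, and Kao~\cite{Kao21} improved the LP-based factor to $9.0927$.

Without capacities, the factor $3$ for outliers in~\cite{CKMN01} was lowered to $2$ by Jain et al.~\cite{JMMSV03} and to $1.52$ by Luo~\cite{Luo26}. With neither capacities nor outliers, Hajiaghayi, Mahdian, and Mirrokni~\cite{HMM26}, building on~\cite{OAI26}, attain the hardness threshold.

\subsection{Technical ideas and their origins}
As in~\cite{Dabas26}, we replace the quota by a common rejection penalty $\lambda$ and raise it along a grid. We also prove a \emph{signed} comparison, in which the algorithm's rejections and the comparator's rejections have the same coefficient. The penalty algorithm and the proof of the comparison are different. They have four ingredients.

\paragraph{Paying for openings with dual prices.}
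Each facility receives a radius in the manner of Mettu and Plaxton~\cite{MP03}, measured against a vector $\nu$ of residual demand. We open the facility when its dual price reaches that radius. The potential is the value of the penalty flow plus the $\nu$-weighted sum of the client prices. If the price at a new facility stays high, its capacity lowers the flow value. If the price falls, the prices of the nearby residual demand fall with it. In every case the potential drops by at least twice the opening cost.

\paragraph{Choosing the residual demand.}
The algorithm is steered by a fractional vector, which we call a \emph{guide}. It first opens the facilities whose guide value is at least one half. Following An, Singh, and Svensson~\cite{ASS14}, it assigns clients to them by a maximum flow bounded by twice the guide. The idea of routing the leftover demand through such a partial assignment is also theirs. We use the minimum cut to separate facilities that can be filled from facilities with a factor two of spare capacity. We then refill the former by a convex quadratic program, whose optimality condition controls the lengths of the routes. This produces the coefficient $49/8$.

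\paragraph{Meeting the quota with one facility.}
Prices increase with $\lambda$, so an opening that is paid for at one penalty is paid for at all larger ones. The open sets are therefore nested, and the two sets that bracket the quota differ in at most one facility. This removes the factor $12/11$ lost in the merge of~\cite{Dabas26}. The extra facility is absorbed by guessing the most expensive facility of the comparator, as in~\cite{CKMN01,Dabas26}.

\paragraph{Finding the guide and balancing the costs.}
Every run returns an affine upper bound on its cost. We use these bounds as cuts, in the round-or-cut style of~\cite{CFLP00,ASS14}, and update the guide by Zinkevich's gradient method~\cite{Zin03}. The last step is the classical combination of cost scaling and greedy augmentation~\cite{GK99,CG05,MYZ06}, which Luo~\cite{Luo26} applies to outliers without capacities.

\paragraph{Organization.}
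Section~\ref{sec:framework} reduces the two theorems to the signed comparison. Section~\ref{sec:penalty} gives the penalty algorithm, and Section~\ref{sec:signed} proves the comparison. The appendices contain the parameter choices, the running-time analysis, and the proof of the augmentation lemma.

\section{The approximation framework}\label{sec:framework}
Assume that the instance is feasible and that $q\ge1$. After deleting facilities of capacity zero and truncating the other capacities, we have $1\le u_i\le n$. Write $f(A)=\sum_{i\in A}f_i$ and $t^+=\max\{t,0\}$.

For $A\subseteq F$, let $\mu(A)$ be the least service cost of assigning $q$ clients to $A$. Call $A$ \emph{feasible} if such an assignment exists. Let $\mu_\lambda(A)$ be the least cost of an assignment to $A$ in which any client may be rejected at cost $\lambda$. Both are minimum-cost flow problems with integral capacities, so allowing fractional assignments does not change their values.

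Put $N=m(n+1)$. A \emph{guide} is any rational vector $z=(x,y)\in(0,1]^N$, with a coordinate $x_{ij}$ for each facility--client pair and a coordinate $y_i$ for each facility. It need not satisfy any further constraint. A solution $O$ has an incidence vector $z^O=(x^O,y^O)\in\{0,1\}^N$. Define
\[
 h(x,y)=2\sum_i f_iy_i+\frac{49}{8}\sum_{i,j}c_{ij}x_{ij},
\]
so that $h(z^O)=2c_f(O)+\frac{49}{8}c_s(O)$.

The penalty algorithm $\operatorname{Sweep}(z,\eta,\Lambda)$ takes a guide, a step $\eta>0$, and a positive multiple $\Lambda$ of $\eta$. It outputs a sequence of \emph{states} $(A,\lambda)$. The first state has $\lambda=0$ and the last has $\lambda=\Lambda$. Each later state arises from its predecessor by adding one facility to $A$ or by adding $\eta$ to $\lambda$.

\begin{theorem}\label{thm:signed}
For every state $(A,\lambda)$ of $\operatorname{Sweep}(z,\eta,\Lambda)$, one can compute in polynomial time an affine function $\ell:\mathbb R^N\to\mathbb R$ with the following properties.
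\begin{enumerate}[label=(\roman*)]
\item Every feasible solution $O$ satisfies
\begin{equation}\label{eq:signed}
 f(A)+\mu_\lambda(A)-\lambda L\le\ell(z^O)+n\eta.
\end{equation}
\item At the guide, $\ell(z)\le h(z)$.
\item All slopes of $\ell$ are nonnegative. The slope for a pair $(i,j)$ is at most $\lambda+\bigl(3+\frac1{2x_{ij}}\bigr)c_{ij}$, and the slope for a facility $i$ is at most $2f_i+n\lambda$.
\end{enumerate}
\end{theorem}

We next turn the left side of~\eqref{eq:signed} into the cost of a feasible solution, and then find a guide for which the right side is nearly at most $h(z^O)$.

\subsection{Meeting the quota}\label{sec:quota}
For each state, compute an integral assignment attaining $\mu_\lambda(A)$. For the first state, choose the assignment that rejects everyone. The \emph{critical state} is the predecessor of the first state whose assignment serves at least $q$ clients. If there is no such state, the critical state is the last one.

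\begin{lemma}\label{lem:quota}
Suppose that all opening costs are at most $M$. Let $(A,\lambda)$ be the critical state and put $V=f(A)+\mu_\lambda(A)-\lambda L$. If $V<\Lambda$, then the critical state has a successor $(A',\lambda')$, the set $A'$ is feasible, and
\[
 f(A')+\mu(A')\le V+M+n\eta.
\]
\end{lemma}

\begin{proof}
If the last state is critical, its assignment rejects at least $L+1$ clients at penalty $\Lambda$, and so $V\ge\Lambda$. Hence a successor exists. Evaluate the assignments of both states at penalty $\lambda$. The first costs $\mu_\lambda(A)$. The second costs at most $\mu_{\lambda'}(A')\le\mu_\lambda(A)+n\eta$. The first rejects more than $L$ clients and the second at most $L$, so some convex combination rejects exactly $L$. This combination uses only $A'$, and its service cost is at most $\mu_\lambda(A)+n\eta-\lambda L$. Finally, $f(A')\le f(A)+M$.
\end{proof}

\subsection{Finding a guide}\label{sec:guide}
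The function $\ell-h$ is nonpositive at the guide that produced it. The following form of the regret bound in~\cite{Zin03} makes it nearly nonpositive at an unknown point.

\begin{lemma}\label{lem:regret}
Let $R$ be a positive integer, $G>0$, and $Z=[1/R,1]^N$. Suppose that an oracle, given a guide $z\in Z$, returns an affine function $\psi_z$ with $\psi_z(z)\le0$ and all slopes in $[-G,G]$. One can make $R^4$ queries, with coordinates that are multiples of $R^{-4}$, so that for every $\bar z\in Z$ some query $z$ has $\psi_z(\bar z)\le2NG/R^2$.
\end{lemma}

\begin{proof}
Put $K=R^2$ and start from the all-ones vector $z_1$. After querying $z_t$, obtain $d_t$ from $\nabla\psi_{z_t}/G$ by rounding each coordinate toward zero to a multiple of $1/K$. Let $z_{t+1}$ be $z_t+d_t/K$ with each coordinate clipped to $[1/R,1]$. Clipping does not increase the Euclidean distance to $\bar z$, so
\[
 \|z_{t+1}-\bar z\|^2\le\|z_t-\bar z\|^2-\frac2K\langle d_t,\bar z-z_t\rangle+\frac N{K^2}.
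\]
Sum over $t=1,\ldots,K^2$ and use $\|z_1-\bar z\|^2\le N$. Some $t$ then has $\langle d_t,\bar z-z_t\rangle\le N/K$. Undoing the rounding changes this inner product by at most $N/K$. Thus $\psi_{z_t}(\bar z)\le\psi_{z_t}(z_t)+2NG/K$.
\end{proof}

We use the oracle that runs the sweep and returns $\ell-h$ for its critical state. By Lemmas~\ref{lem:quota} and~\ref{lem:regret}, one query gives a feasible solution of cost at most $h(z^O)+M$, up to small errors. To absorb $M$, guess the most expensive facility of $O$, delete all costlier facilities, and make the guessed one free. This lowers $h(z^O)$ by $2M$, which covers both the extra facility and the guessed one. Appendix~\ref{app:complete} supplies the parameters and proves Theorem~\ref{thm:bifactor}.

\subsection{Balancing opening and service costs}\label{sec:balance}
\emph{Greedy augmentation} starts from a feasible set $A$ and first adds all facilities of cost zero. Then, while some $i\notin A$ has $\mu(A)-\mu(A\cup\{i\})>f_i$, it adds a facility that maximizes the ratio of this saving to $f_i$. The usual guarantee~\cite{CG05,MYZ06} holds with capacities and outliers; Appendix~\ref{app:augment} gives the proof.

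\begin{lemma}\label{lem:augment}
For every $\delta\ge1$ and every feasible solution $O$, greedy augmentation started at a feasible set $A$ returns a solution of cost at most
\[
 f(A)+c_f(O)\ln\delta+c_s(O)+\frac{\mu(A)-c_s(O)}{\delta}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\delta=2.614$ and $\eps=10^{-5}$, and let $O$ be optimal. Apply Theorem~\ref{thm:bifactor} with opening costs $\delta f_i$. The resulting open set $A$ satisfies
\[
 \delta f(A)+\mu(A)\le(1+\eps)\Bigl(2\delta c_f(O)+\frac{49}8c_s(O)\Bigr).
\]
Run greedy augmentation from $A$ with the original opening costs. By Lemma~\ref{lem:augment}, its output costs at most
\[
 (2+2\eps+\ln\delta)\,c_f(O)+\Bigl(1+\frac{\frac{49}8(1+\eps)-1}{\delta}\Bigr)c_s(O).
\]
Since $\ln2.614<0.9609$ and $5.1251/2.614<1.9607$, both coefficients are less than $2.961$.
\end{proof}

\section{The penalty algorithm}\label{sec:penalty}
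Fix a guide $z=(x,y)$. The algorithm starts from the open set
\[
 A_0=\{i\in F:y_i\ge1/2\}.
\]

\subsection{A reference assignment and the radii}\label{sec:reference}
Form a network with an arc of capacity $1$ from a source to each client, an arc of capacity $2x_{ij}$ from each client $j$ to each $i\in A_0$, and an arc of capacity $u_i$ from each $i\in A_0$ to a sink. Let $g^0$ be a maximum flow. Let $C_1$ and $F_1$ be the clients and facilities reachable from the source in its residual network, and put
\[
 C_0=C\setminus C_1,\qquad F_0=A_0\setminus F_1,\qquad F_2=F\setminus A_0.
\]
Arcs leaving the reachable set are full, and arcs entering it are empty. Therefore $g^0$ assigns every client of $C_0$ completely, and only to $F_0$. The cost of this part is
\begin{equation}\label{eq:c0}
 c_0:=\sum_{F_0\times C_0}c_{ij}g^0_{ij}\le2\sum_{F_0\times C_0}c_{ij}x_{ij}.
\end{equation}
Let $v_i$ be the capacity that it leaves for $C_1$. Thus $v_i=u_i-\sum_{j\in C_0}g^0_{ij}$ for $i\in F_0$, and $v_i=u_i$ otherwise. The arcs from $C_1$ to $F_0$ are full, so
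\begin{equation}\label{eq:spare}
 v_i\ge2\sum_{j\in C_1}x_{ij}\qquad(i\in F_0).
\end{equation}

The flow $g^0$ also fills every facility of $F_1$, using only clients of $C_1$. Its restriction to $F_1\times C_1$ is therefore feasible for the convex quadratic program
\begin{equation}\label{eq:qp}
 \min\Bigl\{\sum_{F_1\times C_1}\frac{c_{ij}g_{ij}^2}{x_{ij}}\;:\;
 g\ge0,\quad \sum_{j\in C_1}g_{ij}=u_i\ \ (i\in F_1),\quad
 \sum_{i\in F_1}g_{ij}\le1\ \ (j\in C_1)\Bigr\}.
\end{equation}
Let $g$ be an optimal solution. We call it the \emph{reference assignment} and write $\gamma_{ij}=g_{ij}/x_{ij}$. Comparing with $g^0\le2x$ gives
\begin{equation}\label{eq:energy}
 \sum_{F_1\times C_1}c_{ij}x_{ij}\gamma_{ij}^2\le4\sum_{F_1\times C_1}c_{ij}x_{ij}.
\end{equation}

The \emph{residual demand} of $j\in C_1$ is $\nu_j=1-\sum_{i\in F_1}g_{ij}$. For a vector $\xi$ indexed by $C_1$, write $|\xi|=\sum_j\xi_j$. The \emph{radius} of $i\in F_2$ is
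\begin{equation}\label{eq:radius}
 \rho_i=\min\Bigl\{\frac{2f_i+2\sum_j\xi_jc_{ij}}{|\xi|}\;:\;0\le\xi\le\nu,\quad0<|\xi|\le u_i\Bigr\},
\end{equation}
with $\rho_i=\infty$ if $|\nu|=0$. For a fixed value of $|\xi|$ it is best to take the nearest demand first. The resulting ratio is nonincreasing in $|\xi|$ up to the first breakpoint, and monotone between consecutive breakpoints. The minimum is therefore attained, and sorting finds it.

\subsection{Prices}\label{sec:prices}
Let $\Pi_\lambda$ be the set of vectors $\pi\in[0,\lambda]^{F\cup C_1}$ with $|\pi_p-\pi_{p'}|\le c_{pp'}$ for all $p,p'$. For $A\supseteq A_0$ define
\begin{equation}\label{eq:dual}
 D_A(\pi)=\sum_{j\in C_1}\pi_j-\sum_{i\in A}v_i\pi_i-\sum_{i\notin A}u_i(\pi_i-\rho_i)^+,
 \qquad
 \Psi(A,\lambda)=\max_{\pi\in\Pi_\lambda}D_A(\pi).
\end{equation}
This is the dual of a penalty assignment problem for $C_1$ in which a closed facility $i$ can be used at a surcharge of $\rho_i$ per unit. For $A_0\subseteq A\subseteq A'$,
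\begin{equation}\label{eq:difference}
 D_A(\pi)-D_{A'}(\pi)=\sum_{i\in A'\setminus A}u_i\min\{\pi_i,\rho_i\}.
\end{equation}
The next lemma is an instance of Topkis's monotonicity argument~\cite{Top78}.

\begin{lemma}\label{lem:monotone}
The function $D_A$ has a coordinatewise greatest maximizer $\pi^{A,\lambda}$ on $\Pi_\lambda$. If $A\subseteq A'$ and $\lambda'\le\lambda$, then $\pi^{A',\lambda'}\le\pi^{A,\lambda}$.
\end{lemma}

\begin{proof}
Let $\pi$ be a maximizer for $(A,\lambda)$ and $\pi'$ a maximizer for $(A',\lambda')$. Their coordinatewise maximum $\pi\vee\pi'$ lies in $\Pi_\lambda$, and their minimum $\pi\wedge\pi'$ lies in $\Pi_{\lambda'}$. Since $D_A$ is separable and~\eqref{eq:difference} is nondecreasing in $\pi$,
\[
 D_A(\pi\vee\pi')-D_A(\pi)=D_A(\pi')-D_A(\pi\wedge\pi')
 \ge D_{A'}(\pi')-D_{A'}(\pi\wedge\pi')\ge0.
\]
Thus $\pi\vee\pi'$ is also a maximizer for $(A,\lambda)$. Taking $(A',\lambda')=(A,\lambda)$ shows that a maximizer of largest coordinate sum is greatest. Taking $\pi=\pi^{A,\lambda}$ then gives the second assertion.
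\end{proof}

Call $(A,\lambda)$ \emph{settled} if $\pi^{A,\lambda}_i<\rho_i$ for every $i\notin A$.

\begin{lemma}\label{lem:settled}
If $(A,\lambda)$ is settled, then $\mu_\lambda(A)\le c_0+\Psi(A,\lambda)$.
\end{lemma}

\begin{proof}
Near $\pi^{A,\lambda}$, the function $D_A$ equals the linear function $E(\pi)=\sum_{j\in C_1}\pi_j-\sum_{i\in A}v_i\pi_i$. Since $\Pi_\lambda$ is convex, the maximum of $E$ on $\Pi_\lambda$ is $\Psi(A,\lambda)$.

Consider the cheapest fractional assignment of $C_1$ to $A$ with capacities $v_i$ and rejection cost $\lambda$. By linear programming duality, its cost equals $\sum_j\alpha_j-\sum_{i\in A}v_i\beta_i$ for some $\beta\ge0$ and some $\alpha$ with $\alpha_j\le\lambda$ and $\alpha_j\le\beta_i+c_{ij}$. The vector
\[
 \pi_p=\min\bigl\{\lambda,\ \min_{i\in A}(\beta_i+c_{ip})\bigr\}
\]
belongs to $\Pi_\lambda$ and has $\pi_j\ge\alpha_j$ and $\pi_i\le\beta_i$ for $j\in C_1$ and $i\in A$. The assignment therefore costs at most $E(\pi)\le\Psi(A,\lambda)$. Assign $C_0$ according to $g^0$.
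\end{proof}

\subsection{The sweep}\label{sec:sweep}
The procedure $\operatorname{Sweep}(z,\eta,\Lambda)$ computes the radii and sets $A=A_0$. For $\lambda=0,\eta,2\eta,\ldots,\Lambda$ in turn, it does the following:
\begin{quote}
While some $i\notin A$ has $\pi^{A,\lambda}_i\ge\rho_i$, add one such facility to $A$.
\end{quote}
Its states are all the pairs $(A,\lambda)$ that occur, in order.

Every state satisfies
\begin{equation}\label{eq:state}
 \mu_\lambda(A)\le c_0+\Psi(A,\lambda)+n\eta.
\end{equation}
This is immediate for $\lambda=0$. Otherwise $A$ contains the set with which the iteration for $\lambda-\eta$ ended. That set is settled at $\lambda-\eta$, and by Lemma~\ref{lem:monotone} so is $A$. Lemma~\ref{lem:settled} gives
\[
 \mu_\lambda(A)\le\mu_{\lambda-\eta}(A)+n\eta\le c_0+\Psi(A,\lambda-\eta)+n\eta,
\]
and $\Psi$ is nondecreasing in the penalty.

\section{The signed penalty comparison}\label{sec:signed}
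We now prove Theorem~\ref{thm:signed}. Fix a state $(A,\lambda)$. All prices in this section are taken at this value of $\lambda$, even for sets that the sweep visited at smaller penalties. For $X\supseteq A_0$ write
\[
 \pi^X=\pi^{X,\lambda},\qquad \Psi(X)=\Psi(X,\lambda),\qquad
 W(X)=\sum_{j\in C_1}\nu_j\pi^X_j.
\]
The potential is $\Psi+W$. We first charge the algorithm's cost to the initial potential, and then compare that potential with $O$.

\subsection{Paying for the openings}\label{sec:pay}

\begin{lemma}\label{lem:drop}
If $i\notin X$, $\pi^X_i\ge\rho_i$, and $X'=X\cup\{i\}$, then
\[
 \Psi(X')+W(X')\le\Psi(X)+W(X)-2f_i.
\]
\end{lemma}

\begin{proof}
Let $\xi$ attain the minimum in~\eqref{eq:radius}, and put $t=\min\{\pi^{X'}_i,\rho_i\}\ge0$. By~\eqref{eq:difference},
\[
 \Psi(X)-\Psi(X')\ge D_X(\pi^{X'})-D_{X'}(\pi^{X'})=u_it\ge|\xi|t.
\]
Lemma~\ref{lem:monotone} gives $\pi^{X'}\le\pi^X$. Hence $\pi^X_i-\pi^{X'}_i\ge\rho_i-t$ for either value of $t$. Using $\xi\le\nu$ and the Lipschitz condition on both price vectors, we get
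\[
 W(X)-W(X')\ge\sum_j\xi_j\bigl(\pi^X_j-\pi^{X'}_j\bigr)
 \ge\sum_j\xi_j(\rho_i-t-2c_{ij})=2f_i-|\xi|t.
\]
Add the two inequalities.
\end{proof}

Suppose that the sweep added $i$ to $X$ at a penalty $\lambda'\le\lambda$. Then $\pi^X_i\ge\pi^{X,\lambda'}_i\ge\rho_i$ by Lemma~\ref{lem:monotone}. Thus Lemma~\ref{lem:drop} applies to every opening on the way from $A_0$ to $A$, and
\begin{equation}\label{eq:telescope}
 2f(A\setminus A_0)+\Psi(A)+W(A)\le\Psi(A_0)+W(A_0).
\end{equation}

The reference assignment fills $F_1$, so every vector $\pi$ satisfies
\begin{equation}\label{eq:cancel}
 \sum_{j\in C_1}\pi_j-\sum_{i\in F_1}u_i\pi_i
 =\sum_{j\in C_1}\nu_j\pi_j+\sum_{F_1\times C_1}g_{ij}(\pi_j-\pi_i).
\end{equation}
Applied to $\pi^A$, this gives $\Psi(A)\le W(A)+\sum g_{ij}c_{ij}$, since the other terms of $D_A$ are nonpositive. From now on write
\[
 \pi=\pi^{A_0},\qquad \Delta_{ij}=\pi_j-\pi_i\in[-c_{ij},c_{ij}].
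\]
Applied to $\pi$, the same identity gives
\[
 \Psi(A_0)=W(A_0)+\sum_{F_1\times C_1}g_{ij}\Delta_{ij}
 -\sum_{i\in F_0}v_i\pi_i-\sum_{i\in F_2}u_i(\pi_i-\rho_i)^+.
\]
Substitute both relations into~\eqref{eq:telescope} and divide by two:
\begin{equation}\label{eq:paid}
\begin{split}
 f(A\setminus A_0)+\Psi(A)\le{}&W(A_0)+\frac12\sum_{F_1\times C_1}g_{ij}(c_{ij}+\Delta_{ij})\\
 &-\frac12\sum_{i\in F_0}v_i\pi_i-\frac12\sum_{i\in F_2}u_i(\pi_i-\rho_i)^+.
\end{split}
\end{equation}
The negative terms credit only half of each capacity. This will suffice, because the guide uses at most half of $v_i$ on $F_0$ and has $y_i<1/2$ on $F_2$.

\subsection{Routing the residual demand}\label{sec:route}
Fix a feasible solution $O$, and set $\sigma_O(j)=\perp$ for a rejected client. Consider the directed graph with a \emph{forward} arc from each $j\in C_1$ to $\sigma_O(j)$, and a \emph{backward} arc from each $i\in F_1$ to each $j\in C_1$.

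\begin{lemma}\label{lem:route}
There is a weighted family of paths in this graph, each ending in $F_0\cup F_2\cup\{\perp\}$, such that the paths starting at $j\in C_1$ have total weight $\nu_j$. Each forward arc carries weight at most $1$, and the backward arc from $i$ to $j$ carries weight at most $g_{ij}$.
\end{lemma}

\begin{proof}
For $t\in[0,1]^{C_1}$ and $i\in F_1$, let $t(i)$ be the sum of $t_k$ over the clients $k\in C_1$ with $\sigma_O(k)=i$. Then $t(i)\le u_i$. Hence the continuous map
\[
 t\longmapsto\Bigl(\nu_j+\sum_{i\in F_1}g_{ij}\frac{t(i)}{u_i}\Bigr)_{j\in C_1}
\]
sends the cube into itself and has a fixed point $t$. Put flow $t_j$ on the forward arc of $j$, and flow $g_{ij}t(i)/u_i$ on the backward arc from $i$ to $j$. Flow is conserved on $F_1$, and the net outflow at $j$ is $\nu_j$. The remaining nodes have no outgoing arcs. Decompose the flow into paths and cycles, and discard the cycles.
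\end{proof}

Let $a_{ij}\le x^O_{ij}$ be the weight that these paths send from $j$ to $i$, and let $b_{ij}\le g_{ij}$ be the weight from $i$ to $j$. Put $a_i=\sum_{j\in C_1}a_{ij}$.

Write the price at the start of each path as the price at its end plus the price differences along it. For a path to $\perp$, stop at its last client, whose price is at most $\lambda$. Such paths have total weight at most $L$. Therefore
\begin{equation}\label{eq:paths}
 W(A_0)\le\lambda L+\sum_{F\times C_1}a_{ij}\Delta_{ij}
 -\sum_{F_1\times C_1}b_{ij}\Delta_{ij}+\sum_{i\in F_0\cup F_2}a_i\pi_i.
\end{equation}

Consider $i\in F_2$ with $a_i>0$. It is open in $O$, and $a_i\le u_i$. Let $\xi^i_j$ be the weight of the paths that start at $j$ and end at $i$. This vector is admissible in~\eqref{eq:radius} and has $|\xi^i|=a_i$, so
\[
 a_i\pi_i\le a_i\rho_i+u_i(\pi_i-\rho_i)^+
 \le2f_i+2\sum_j\xi^i_jc_{ij}+u_i(\pi_i-\rho_i)^+.
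\]
By the triangle inequality, $c_{ij}$ is at most the length of any path from $j$ to $i$. Summing over $F_2$ gives
\begin{equation}\label{eq:ends}
 \sum_{i\in F_2}a_i\pi_i\le\sum_{i\in F_2}y^O_i\bigl(2f_i+u_i(\pi_i-\rho_i)^+\bigr)
 +2\sum_{F_2\times C_1}a_{ij}c_{ij}+2\sum_{F_1\times C_1}(a_{ij}+b_{ij})c_{ij}.
\end{equation}

The quadratic program supplies one more inequality. The vector $g+a-b$, restricted to $F_1\times C_1$, is feasible for~\eqref{eq:qp}. Indeed, it is nonnegative, its facility sums are unchanged, and its sum at client $j$ exceeds that of $g$ by at most $\nu_j$. The derivative of the objective at $g$ in the direction $a-b$ is therefore nonnegative:
\begin{equation}\label{eq:first-order}
 0\le\sum_{F_1\times C_1}\gamma_{ij}c_{ij}(a_{ij}-b_{ij}).
\end{equation}

\subsection{Summing the inequalities}\label{sec:sum}
Substitute~\eqref{eq:paths} and~\eqref{eq:ends} into~\eqref{eq:paid}, and add one half of~\eqref{eq:first-order}. A pair in $F_2\times C_1$ contributes $a_{ij}(2c_{ij}+\Delta_{ij})\le3c_{ij}x^O_{ij}$. A pair in $F_0\times C_1$ contributes $a_{ij}(\Delta_{ij}+\pi_i)\le(c_{ij}+\pi_i)x^O_{ij}$. A pair in $F_1\times C_1$ contributes
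\[
 a_{ij}\bigl(2c_{ij}+\Delta_{ij}+\tfrac12\gamma_{ij}c_{ij}\bigr)
 +b_{ij}\bigl(2c_{ij}-\Delta_{ij}-\tfrac12\gamma_{ij}c_{ij}\bigr)
 +\tfrac12g_{ij}(c_{ij}+\Delta_{ij}).
\]
The first bracket is nonnegative, and $0\le b_{ij}\le g_{ij}$. This contribution is therefore at most $\ell_{ij}(x^O_{ij})$, where
\[
 \ell_{ij}(t)=t\bigl(2c_{ij}+\Delta_{ij}+\tfrac12\gamma_{ij}c_{ij}\bigr)
 +g_{ij}\bigl(2c_{ij}-\Delta_{ij}-\tfrac12\gamma_{ij}c_{ij}\bigr)^+
 +\tfrac12g_{ij}(c_{ij}+\Delta_{ij}).
\]
Define
\begin{equation}\label{eq:ell}
\begin{split}
 \ell(x',y')={}&f(A_0)+c_0+\sum_{F_1\times C_1}\ell_{ij}(x'_{ij})
 +\sum_{F_0\times C_1}c_{ij}x'_{ij}+3\sum_{F_2\times C_1}c_{ij}x'_{ij}+2\sum_{i\in F_2}f_iy'_i\\
 &+\sum_{i\in F_0}\pi_i\Bigl(\sum_{j\in C_1}x'_{ij}-\frac{v_i}2\Bigr)
 +\sum_{i\in F_2}u_i(\pi_i-\rho_i)^+\Bigl(y'_i-\frac12\Bigr).
\end{split}
\end{equation}
This function does not depend on $O$. We have shown that $f(A)+c_0+\Psi(A)-\lambda L\le\ell(z^O)$. Together with~\eqref{eq:state}, this proves part~(i) of Theorem~\ref{thm:signed}. Part~(iii) can be read from~\eqref{eq:ell}, using $0\le\pi_i\le\lambda$, $u_i\le n$, and $\gamma_{ij}\le1/x_{ij}$.

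For part~(ii) we need an elementary inequality.

\begin{lemma}\label{lem:scalar}
For $\gamma\ge0$ and $-1\le s\le1$,
\[
 2+s+\frac\gamma2+\gamma\Bigl(2-s-\frac\gamma2\Bigr)^++\frac\gamma2(1+s)\le5+\frac9{32}\gamma^2.
\]
\end{lemma}

\begin{proof}
The left side is convex in $s$, so it suffices to check $s=\pm1$. At $s=1$ it is the larger of $3+\frac32\gamma$ and $3+\frac52\gamma-\frac12\gamma^2$. The right side exceeds these by $(3\gamma-8)^2/32$ and $(5\gamma-8)^2/32$, respectively. At $s=-1$ it is the larger of $1+\frac12\gamma$ and
\[
 1+\tfrac72\gamma-\tfrac12\gamma^2=3+\tfrac32\gamma-\tfrac12(\gamma-2)^2.
\]
Both are at most $3+\frac32\gamma$.
\end{proof}

Apply the lemma with $\gamma=\gamma_{ij}$ and with $s\in[-1,1]$ chosen so that $\Delta_{ij}=sc_{ij}$. Multiply by $c_{ij}x_{ij}$, sum, and use~\eqref{eq:energy}:
\[
 \sum_{F_1\times C_1}\ell_{ij}(x_{ij})
 \le\sum_{F_1\times C_1}c_{ij}x_{ij}\Bigl(5+\frac9{32}\gamma_{ij}^2\Bigr)
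 \le\frac{49}8\sum_{F_1\times C_1}c_{ij}x_{ij}.
\]
At the guide, the second line of~\eqref{eq:ell} is nonpositive, by~\eqref{eq:spare} and because $y_i<1/2$ on $F_2$. Also $f(A_0)\le2\sum_{i\in A_0}f_iy_i$, and $c_0$ is bounded by~\eqref{eq:c0}. The four sets of pairs that are charged, namely $F_0\times C_0$, $F_0\times C_1$, $F_1\times C_1$, and $F_2\times C_1$, are disjoint. Hence $\ell(z)\le h(z)$. Appendix~\ref{app:complete} verifies that $\ell$ is computable in polynomial time, which completes the proof of Theorem~\ref{thm:signed}.\hfill$\square$

\appendix
\section{The complete algorithm and its running time}\label{app:complete}
We prove Theorem~\ref{thm:bifactor}. Let $O$ minimize $2c_f(O)+\frac{49}8c_s(O)$ among feasible solutions, and call the minimum $H$. It suffices to find a solution of cost at most $(1+\eps)H$. One flow computation on the facilities of cost zero finds a solution of cost zero if there is one, so assume $H>0$.

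\paragraph{Branches and parameters.}
The value $H$ lies between the smallest positive opening cost or distance and $2f(F)+7n\max_{i,j}c_{ij}$. Try powers of two $B$ covering this range; one of them has $H\le B\le2H$. For each $B$, try each facility $i_0$ with $f_{i_0}\le B$, and put $M=f_{i_0}$. Delete the facilities that cost more than $M$ and set the cost of $i_0$ to zero. With $N$ referring to the remaining instance, choose
\[
 \Lambda=3B,\qquad R=\Bigl\lceil\frac{72N}{\eps}\Bigr\rceil,\qquad
 \eta=\frac\Lambda R,\qquad G=R\Lambda.
\]
Replace every distance by its minimum with $\Lambda$; the result is again a metric. Below, $f$, $h$, and $\mu$ refer to this modified instance.

On a query $z\in[1/R,1]^N$, run $\operatorname{Sweep}(z,\eta,\Lambda)$ and find its critical state. If that state has a successor, record the successor's open set. Answer with $\psi_z=\ell-h$, where $\ell$ is the function of Theorem~\ref{thm:signed} for the critical state. By part~(ii), $\psi_z(z)\le0$. By part~(iii), the slopes of $\ell$ lie between zero and $\max\{4+R/2,\,n+2\}\Lambda\le G$. The slopes of $h$ lie between zero and $7\Lambda\le G$. Thus Lemma~\ref{lem:regret} applies, and we make its $R^4$ queries. At the end, return the recorded set of least original cost over all branches, with an optimal assignment of $q$ clients.

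\paragraph{Approximation guarantee.}
Take the scale with $H\le B\le2H$, and let $i_0$ be a most expensive facility of $O$. This branch is tried because $M\le H/2$. The solution $O$ survives in it, and $h(z^O)\le H-2M$.

Obtain $\bar z$ from $z^O$ by raising every zero coordinate to $1/R$. Then $h(\bar z)\le h(z^O)+7N\Lambda/R$. By Lemma~\ref{lem:regret}, some query has $\ell(\bar z)\le h(\bar z)+2N\Lambda/R$. Since $\ell$ has nonnegative slopes, $\ell(z^O)\le\ell(\bar z)$. By~\eqref{eq:signed} and $n\le N$, the critical state of this query has value
\[
 V\le H-2M+\frac{10N\Lambda}R.
\]
As $3H\le\Lambda\le6H$, we have $11N\Lambda/R\le\eps H$, and hence $V\le2H<\Lambda$. By Lemma~\ref{lem:quota}, this query records a feasible set $A'$ with
\[
 f(A')+\mu(A')\le H-M+\frac{11N\Lambda}R\le(1+\eps)H-M.
\]
This is less than $\Lambda$, so an optimal integral assignment to $A'$ uses no shortened distance. Restoring the cost of $i_0$ adds at most $M$. The original cost is therefore at most $(1+\eps)H$.

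\paragraph{Running time.}
There are polynomially many branches, each with $R^4$ sweeps. A sweep starts with one maximum flow, the program~\eqref{eq:qp}, and one sort for each radius. A convex quadratic function with rational coefficients can be minimized exactly over a nonempty rational polytope in polynomial time~\cite{KTK80}. In particular, $g$, $\nu$, and the finite radii are rational and have polynomial encoding length.

A sweep has at most $R+m+1$ states. For each of them, $\pi^{A,\lambda}$ is found by two linear programs: first maximize the concave piecewise linear function $D_A$, and then maximize the coordinate sum among its maximizers. The assignment attaining $\mu_\lambda(A)$ is a minimum-cost flow. The function $\ell$ is given explicitly by~\eqref{eq:ell} once $\pi^{A_0,\lambda}$ is known. All guides lie on the grid of multiples of $R^{-4}$, so encoding lengths do not grow from one query to the next. The total time is polynomial in the input length and $1/\eps$.\hfill$\square$

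\section{Proof of Lemma~\ref{lem:augment}}\label{app:augment}
We first show that every feasible set $A$ satisfies
\begin{equation}\label{eq:savings}
 \sum_{i\in F_O\setminus A}\bigl(\mu(A)-\mu(A\cup\{i\})\bigr)\ge\mu(A)-c_s(O).
\end{equation}
This is a form of the supermodularity of transportation costs, used for CFL in~\cite{CW05}. Treat rejection as an extra open facility of capacity $L$ that serves every client at cost zero; the argument needs no metric. Compare optimal assignments for $A$ and for $A\cup F_O$. For each client on which they differ, draw an arc from its first facility to its second. These arcs decompose into cycles and paths, where each path runs from a facility whose load decreases to one whose load increases. Applying any subfamily to the first assignment keeps every load between its two values.

A facility outside $A$, other than the extra one, has no outgoing arc. The paths ending at $i\in F_O\setminus A$ can therefore be applied using only $A\cup\{i\}$, and together they save at most $\mu(A)-\mu(A\cup\{i\})$. Every other component can be applied using only $A$, so its saving is nonpositive. The total saving is $\mu(A)-\mu(A\cup F_O)\ge\mu(A)-c_s(O)$. This proves~\eqref{eq:savings}.

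Put $P=c_f(O)$, and let $t=\mu(A)-c_s(O)$ for the current set $A$. Let $t_0$ be its initial value. If $P=0$, opening the free facilities gives $t\le\min\{t_0,0\}\le t_0/\delta$. Later steps only lower the total cost, so the lemma follows. Suppose that $P>0$, and define the increasing concave function
\[
 \phi(t)=\begin{cases}t,&t\le P,\\ P+P\ln(t/P),&t>P.\end{cases}
\]
We claim that $f(A)+\phi(t)$ never increases. This is clear when free facilities are added. Consider a later step that adds $i$ and saves $s$. If $t\le P$, then $f_i<s=\phi'(t)s$. If $t>P$, then~\eqref{eq:savings} provides a facility with ratio at least $t/P>1$, so $f_i\le(P/t)s=\phi'(t)s$. In both cases concavity gives $f_i\le\phi(t)-\phi(t-s)$, as claimed.

The same argument shows that the procedure cannot stop while $t>P$. At termination $\phi(t)=t$, so the total cost is $f(A)+\phi(t)+c_s(O)$. This is at most the initial opening cost plus $\phi(t_0)+c_s(O)$. The tangent to $\phi$ at $\delta P$ gives $\phi(t_0)\le P\ln\delta+t_0/\delta$, and the lemma follows.\hfill$\square$

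\end{document}
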